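\documentclass[a4paper,10pt]{article}
\usepackage{fullpage,amsmath,amssymb,amsthm,enumerate,hyperref}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newcommand{\OPT}{\mathrm{OPT}}
\newcommand{\eps}{\varepsilon}
\newcommand{\E}{\mathbb{E}}

\title{The Randomized Competitive Ratio of Page Migration,\\ With and Without Predictions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We determine the optimal randomized competitive ratio of \emph{page migration} in general metric spaces, for every page size $D$. It tends to $1+\phi\approx2.618$ as $D$ grows. Thus the upper bound of Westbrook'94 is optimal; the previous lower bound was $2+1/(2D)$. More generally, for every $w$ we find the optimal ratio of algorithms that receive exact predictions of the next $w$ requests. We also improve both bounds for deterministic algorithms. For large $D$, we raise the lower bound from $3+\eps$ to $2+\sqrt3\approx3.732$ and reduce the upper bound from $4$ to $3.98$.
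\end{abstract}

\section{Introduction}

Predictions are valuable to an online algorithm to the extent that they let it do something that is impossible without them. To measure this value one has to know what is possible without predictions, and how that changes as more of the future is revealed. For page migration, one of the oldest problems in competitive analysis, even the first question has been open.

In this problem, introduced by Black and Sleator~\cite{BS}, a page of size $D$ is stored at a point of a metric space. Requests arrive at points of the space, and each costs its distance to the page. The page may be moved at a cost of $D$ times the distance travelled. Indyk, Mallmann-Trenn, Mitrovi\'c and Rubinfeld~\cite{IMMR} showed that a prediction of the \emph{entire} input, with few and well-spread errors, gives a competitive ratio close to $1$.

The classical bounds to which they compare this result are far from matching. For randomized algorithms against an oblivious adversary, Westbrook~\cite{W} achieved a ratio that tends to $1+\phi$ as $D\to\infty$, where $\phi=(1+\sqrt5)/2$. The best lower bound we know of is $2+1/(2D)$, by Chrobak, Larmore, Reingold and Westbrook~\cite{CLRW}, who also matched it on trees and products of trees. For deterministic algorithms, the upper bound went from $7$~\cite{ABF} to $4.086$~\cite{BCI} to $4$~\cite{BBM}. For large $D$, the lower bound of $3$ from~\cite{BS} has only been raised to $3+\eps$, for a small constant $\eps>0$~\cite{M}.

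\paragraph{Our results}
We settle the randomized problem. Say that an algorithm has \emph{horizon} $w$ if it sees the next $w$ unserved requests whenever it places the page. The classical model is $w=0$, and the online model of~\cite{IMMR} is $w=1$. Theorem~\ref{thm:rand} gives the optimal randomized ratio $\rho(D,w)$ for all $D$ and $w$. In the classical model,
\[
\rho(1,0)=\tfrac{14}{5},\qquad \rho(2,0)=\tfrac{62}{23},\qquad \rho(3,0)=\tfrac83,\qquad \lim_{D\to\infty}\rho(D,0)=1+\phi .
\]
If $D\to\infty$ and $w/D\to\omega$, the optimal ratio tends to
\[
2+\frac{2-\omega}{\omega+1+\sqrt5}\quad\text{for }0\le\omega\le2,
\qquad\qquad 1+\frac2\omega\quad\text{for }\omega\ge2 .
\]
So even a flawless predictor brings no asymptotic gain if it sees only $o(D)$ requests ahead. For $\eps\le1$, ratio $1+\eps$ is achievable exactly when $w\ge(2D-1)/\eps$.

For deterministic algorithms in the classical model, Theorem~\ref{thm:det} shows that the optimal ratio lies between $2+\sqrt3-O(D^{-1/2})$ and $3.98+O(1/D)$. This removes about three quarters of the gap and shows that $4$ is not the answer. We do not determine the deterministic ratio exactly.

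Each of our lower bounds holds for all algorithms of the stated kind on one finite metric space, which the algorithm knows in advance.

\subsection{Related Work}

The main new ingredient of Theorem~\ref{thm:rand} is the lower bound. The algorithm that matches it interpolates between two known ones. For $w=0$ it is essentially Westbrook's counter algorithm~\cite{W}, and that upper bound is his. For $w\ge2D-1$ it is the randomized Synchronized Fixed Horizon Control of Lin, Goel and Wierman~\cite{LGW}, who proved a ratio of $1+O(1/w)$ for a broad class of problems. Chung, Graham and Saks~\cite{CGS} studied which graphs allow an exactly optimal solution with finite lookahead when $D=1$.

Bartal, Charikar and Indyk~\cite{BCI} proved a deterministic lower bound of $3.847$ for algorithms that work in phases of fixed length. Bienkowski, Byrka and Mucha~\cite{BBM} raised it to $4.086$ when the adversary may also rebuild the metric between phases. These bounds do not apply to general algorithms. We take our geometric sequence of scales from the ``bipartite play'' of~\cite{BBM}. Our deterministic algorithm uses the regularized median of~\cite{BCI}, and the adaptive phase lengths and path-packing analysis of~\cite{BBM}. What is new in it is the stopping rule. The survey~\cite{B} covers other variants of the problem.

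\section{Preliminaries}

\paragraph{Page Migration}
Fix a finite metric space $(X,d)$, a starting point $p_0$ and a real number $D\ge1$. A \emph{schedule} for requests $s_1,\dots,s_n\in X$ is a sequence of points $a_0=p_0,a_1,\dots,a_n$. Step $t$ costs
\[
D\cdot d(a_{t-1},a_t)+d(a_t,s_t).
\]
For an integer $w\ge0$, an algorithm with \emph{horizon} $w$ chooses $a_t$ knowing only the requests with index at most $t+w-1$. In particular, it notices if there are fewer than $t+w-1$ requests. It is \emph{$c$-competitive} if its expected cost on every fixed input is at most $c\cdot\OPT$ plus a constant independent of the input. Here $\OPT$ is the least cost of a schedule. The classical model forbids a move before the first request. This affects only the additive constant, and our algorithms for $w=0$ make no such move.

\paragraph{Notation}
We write $o_0,\dots,o_n$ for an optimal schedule, and set $x_t=d(o_{t-1},o_t)$ and $y_t=d(o_t,s_t)$. Thus $\OPT=\sum_ty_t+D\sum_tx_t$. The prefix of length $j$ of a word $\tau$ is $\tau_{\le j}$. We write $z_+=\max(z,0)$, and empty sums are zero.

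\section{Proof Overview}

\subsection{The randomized ratio}
Suppose that the optimum walks along a path, the \emph{spine}, and pays $1-\lambda$ per step for moving. Each request hangs off the spine on a \emph{leg} of length $\lambda$. The optimum then pays $1$ per step. An algorithm that cannot use the spine, and jumps to the latest request every $k$ steps, pays per step about
\[
\lambda\Big(2+\frac{2D}k\Big)+(1-\lambda)\Big(1+\frac k{2D}\Big)\ \ge\ 1+\lambda+2\sqrt{\lambda(1-\lambda)} .
\]
The maximum of the right side over $\lambda$ is $1+\phi$.

This space is a tree, and nothing stops an algorithm from using its spine. We therefore hide the spine. Requests are the prefixes of a random word, and \emph{every possible word has its own spine}. Different spines are connected only through request points. The algorithm can enter a spine that fits everything it has seen, but the next unseen letter almost certainly makes it the wrong one. We show that a wrong spine is no more useful than an old request.

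\subsection{The deterministic bounds}
For the lower bound each spine shrinks to a single point, which we call a hub. The algorithm could still sit on an old request, close to the correct hub. To prevent this, the adversary steers the input towards hubs that have no edge to that particular request. This costs the optimum very little. The algorithm then approaches the correct hub only through a geometric sequence of moves, of total length $2+\sqrt3$, while the optimum makes one move of length $1$.

For the upper bound, a phase may end at any of three checkpoints. Each checkpoint has a cost and a budget, both known to the algorithm when it gets there. The three costs and the three budgets have the same sum, so some checkpoint is within budget. The triangle inequality shows that each budget can be charged to the optimum.

\section{Randomized Page Migration}

Let $\chi=\min(w,1)$. For integers $k\ge1$ and for $0<\lambda<1$, define
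\[
\alpha_k=1+\frac{2D-\chi+(k-w)_+}{k},\qquad
\beta_k=1+\frac1{Dk}\sum_{u=1}^{k-w}u,\qquad
g(\lambda)=\min_{k\ge1}\big(\lambda\alpha_k+(1-\lambda)\beta_k\big).
\]
Let $\rho=\rho(D,w)=\sup_{0<\lambda<1}g(\lambda)$.

\begin{theorem}\label{thm:rand}
Let $D\ge1$ and $w\ge0$.
\begin{enumerate}[(A)]
\item For every $c<\rho$ there is a finite metric space on which no randomized algorithm with horizon $w$ is $c$-competitive.
\item On every finite metric space, some randomized algorithm with horizon $w$ has expected cost at most $\rho\cdot\OPT$.
\item If $w\ge2D-1$, then $\rho=1+(2D-1)/w$. Otherwise
\[
\rho=2+\frac{2D-w}{w+(1+\sqrt5)D}+O(1/D).
\]
Moreover, $\rho(D,0)>1+\phi$ for every $D$.
\end{enumerate}
\end{theorem}

\subsection{The Lower Bound -- Theorem~\ref{thm:rand}~(A)}

Fix $\lambda\in(0,1)$ with $g:=g(\lambda)>c$, and note that $g\ge1$. Put
\[
\delta=\frac{1-\lambda}D,\qquad C=D+1+gw+\frac{g^2}{2\delta},\qquad R=g+C .
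\]
Let $n>C$ be a large integer and let $N=n^2$. The constants above do not depend on $n$.

\subsubsection{The metric space}
We define a weighted graph $H$. It has a vertex, called a \emph{site}, for each word of length at most $n$ over the alphabet $[N]$, including the empty word. For each $\tau\in[N]^n$ it also has a path $(\tau,0),(\tau,1),\dots,(\tau,n)$ with edges of length $\delta$, called the \emph{spine} of $\tau$. A \emph{leg} of length $\lambda$ joins $(\tau,j)$ to the site $\tau_{\le j}$. There are no other edges. Let $d_H$ be the shortest-path distance. Our space is the vertex set of $H$ with the metric $d=\min(d_H,R)$.

The input consists of independent \emph{rounds}. In a round we draw $\sigma\in[N]^n$ uniformly and request the sites $s_t=\sigma_{\le t}$ for $t=1,\dots,n$. Serving $s_t$ from $(\sigma,t)$ shows that
\begin{equation}\label{eq:optround}
\text{the offline cost of a round is at most } DR+n(\lambda+D\delta)=DR+n .
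\end{equation}

\subsubsection{Proof}
Fix $\sigma$. The \emph{word} of a site is the site itself, and the word of $(\tau,j)$ is $\tau$. For a vertex $v$, let $\ell(v)$ be the length of the longest common prefix of its word and $\sigma$. Put $\pi(v)=\ell(v)$ if $v$ is a site, and $\pi(v)=\min(j,\ell(v))$ if $v=(\tau,j)$. Thus $\pi\le\ell$ and $\pi(s_t)=\ell(s_t)=t$. An \emph{entry} is a traversal of a leg from a site to a spine. Two facts follow from the definitions.
\begin{enumerate}[(F1)]
\item The value of $\pi$ does not change along a leg, and changes by at most $1$ along a spine edge.
\item Along a walk, $\ell$ increases only at entries. After an entry, the walk has to traverse a leg again to reach a site.
\end{enumerate}
Since sites are incident only to legs, these facts give
\begin{align}
d_H(v,s_t)&\ge\lambda+\delta\,(t-\pi(v))_+ &&\text{if } v\ne s_t,\label{eq:one}\\
d_H(v,s_t)&\ge2\lambda+\delta\,(t-\ell(v)) &&\text{if } \ell(v)<t.\label{eq:two}
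\end{align}

The next lemma bounds the cost of any schedule that never guesses an unseen letter.

\begin{lemma}\label{lem:interval}
Let $I=\{t_1,\dots,t_2\}\subseteq[n]$, and let the vertices $a_t$ satisfy $\ell(a_t)\le t+w-1$ for all $t\in I$. Then
\[
\sum_{t=t_1}^{t_2}d_H(a_t,s_t)+D\sum_{t=t_1+1}^{t_2}d_H(a_{t-1},a_t)\ \ge\ g|I|-C .
\]
\end{lemma}

\begin{proof}
Define
\[
j_0=t_1+w-1,\qquad P=\max\Big(j_0,\max_{t\in I}\pi(a_t)\Big),\qquad m_t=\max\Big(j_0,\max_{t_1\le t'\le t}\ell(a_{t'})\Big).
\]
The hypothesis gives $P\le t_2+w-1$ and $m_t\le t+w-1$. The nondecreasing sequence $\min(m_t,P)$, $t\in I$, starts at $j_0$. It ends at $P$, because $\pi\le\ell$. Let $j_0<j_1<\dots<j_q=P$ be its distinct values, and put $k_i=j_i-j_{i-1}$.

\emph{Movement.} Join consecutive positions by shortest paths in $H$, and let $V$ be the number of entries in the resulting walk. Whenever $m_t$ increases we have $\ell(a_t)>\ell(a_{t-1})$, so $V\ge q$ by (F2). Also by (F2), the walk traverses at least $2V-1$ legs. By (F1) it traverses at least $P-j_0=\sum_ik_i$ spine edges. Hence the movement cost is at least
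\begin{equation}\label{eq:move}
D\lambda(2V-1)+(1-\lambda)\sum_{i=1}^qk_i .
\end{equation}

\emph{Service.} At most $\chi(V+1)$ steps have $a_t=s_t$. Indeed, for $w=0$ the hypothesis excludes such steps, and for any $w$ there is an entry between two of them. Every other step costs at least $\lambda$. Two kinds of steps cost more than this.

First, let $t=j_{i-1}+u$ with $1\le i\le q$ and $1\le u\le k_i-w$. Then $t_1\le t\le P-w<t_2$, so $t\in I$. We have $m_t\le t+w-1<j_i\le P$. So $m_t$ is one of $j_0,\dots,j_{i-1}$, and $\ell(a_t)\le j_{i-1}<t$. By \eqref{eq:two}, this step costs an extra $\lambda+\delta u$.

Second, let $r=(t_2-P)_+$ and $t=P+u$ with $1\le u\le r$. Then $t\in I$ and $\pi(a_t)\le P<t$. By \eqref{eq:one}, this step costs an extra $\delta u$.

All these steps are distinct, so the service cost is at least
\begin{equation}\label{eq:serve}
\lambda|I|-\lambda\chi(V+1)+\sum_{i=1}^q\sum_{u=1}^{k_i-w}(\lambda+\delta u)+\frac{\delta r^2}2 .
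\end{equation}

\emph{Total.} In the sum of \eqref{eq:move} and \eqref{eq:serve}, the coefficient of $V$ is $\lambda(2D-\chi)>0$. Using $V\ge q$, the sum is at least
\[
\lambda|I|-(D+1)+\frac{\delta r^2}2+\sum_{i=1}^q\Big[\lambda(2D-\chi)+(1-\lambda)k_i+\sum_{u=1}^{k_i-w}(\lambda+\delta u)\Big].
\]
The bracket equals $k_i\big(\lambda\alpha_{k_i}+(1-\lambda)\beta_{k_i}-\lambda\big)$, which is at least $k_i(g-\lambda)$. Finally, $\sum_ik_i=P-j_0\ge|I|-w-r$. So the total is at least
\[
g|I|-(D+1)-gw-gr+\frac{\delta r^2}2\ \ge\ g|I|-C.\qedhere
\]
\end{proof}

Now consider one round of a randomized algorithm with horizon $w$. If $t+w\le n$, then $a_t$ is independent of the letter $\sigma_{t+w}$, so $\Pr[\ell(a_t)\ge t+w]\le1/N$. If $t+w>n$, this event is impossible. Therefore, with probability at least $1-1/n$, all steps of the round satisfy $\ell(a_t)\le t+w-1$. Suppose that they do.

Call step $t$ \emph{far} if $d(a_t,s_t)=R$ or $d(a_{t-1},a_t)=R$. Let $F$ be the number of far steps; each of them costs at least $R$. The other steps form at most $F+1$ intervals, and in these steps the costs under $d$ and $d_H$ agree. By Lemma~\ref{lem:interval}, the round costs at least
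\[
FR+g(n-F)-(F+1)C=gn-C .
\]
So the expected cost of each round is at least $(1-1/n)(gn-C)$. For large $n$ this exceeds $c(DR+n)$. By \eqref{eq:optround}, the expected difference between the algorithm's cost and $c\cdot\OPT$ grows linearly with the number of rounds. Hence it is unbounded over fixed inputs, which proves (A).\qed

\subsection{Evaluating the Ratio -- Theorem~\ref{thm:rand}~(C)}

Let $k_0=\max(w,1)$.

\begin{lemma}\label{lem:mix}
Part (C) holds. Moreover, there is a random integer $K\ge k_0$, taking at most two values, such that $\E\alpha_K\le\rho$ and $\E\beta_K\le\rho$.
\end{lemma}

\begin{proof}
For $k<w$ we have $\alpha_k\ge\alpha_w$ and $\beta_k=\beta_w$, so only $k\ge k_0$ matters in the definition of $g$. For such $k$,
\[
\alpha_k=2+\frac{2D-\chi-w}k,\qquad \beta_k=1+\frac1{2D}\Big(k-2w+1+\frac{w(w-1)}k\Big).
\]
If $w\ge2D-1$, then $\chi=1$ and $k=w$ minimizes both sequences. Since $\beta_w=1$, we get $\rho=\alpha_w=1+(2D-1)/w$, and we take $K=w$.

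Otherwise, on $k\ge k_0$, both sequences are convex, $\alpha_k$ strictly decreases, and $\beta_k$ strictly increases to infinity. Also $\alpha_{k_0}>2\ge\beta_{k_0}$. Let $k$ be the largest integer with $\alpha_k\ge\beta_k$. Choose a random $K\in\{k,k+1\}$ with $\E\alpha_K=\E\beta_K$, and call this common value $v$. Then $g(\lambda)\le v$ for all $\lambda$. For some $\lambda\in(0,1)$, the convex sequence $\lambda\alpha_j+(1-\lambda)\beta_j$ has equal values at $j=k$ and $j=k+1$. That value is its minimum and equals $v$. Hence $\rho=v$.

With $z=j-w\ge0$, the condition $\alpha_j\ge\beta_j$ reads $z(z+1)\le2D(2D-\chi+z)$. Thus $k=w+(1+\sqrt5)D+O(1)$, and the estimate in (C) follows from $\alpha_{k+1}\le\rho\le\alpha_k$.

Finally, take $w=0$ and $\lambda=(5+\sqrt5)/10$. For every $j$,
\[
\lambda\alpha_j+(1-\lambda)\beta_j>1+\lambda+\frac{2D\lambda}j+\frac{(1-\lambda)j}{2D}\ge1+\lambda+2\sqrt{\lambda(1-\lambda)}=1+\phi.\qedhere
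\]
\end{proof}

\subsection{The Algorithm -- Theorem~\ref{thm:rand}~(B)}

Put $s_t=a_t=o_t=p_0$ for $t\le0$. The algorithm draws $k$ from the distribution of Lemma~\ref{lem:mix}, and then a uniformly random residue modulo $k$. It divides time into blocks $\{j+1,\dots,j+k\}$, where $j$ has that residue. It begins such a block at $s_j$ and serves the first $k-w$ requests from there.
\begin{itemize}
\item If $w=0$, it then moves to $s_{j+k}$. We charge this move to the block.
\item If $w\ge1$, it now sees the rest of the block. It follows a cheapest schedule for the rest that ends with $a_{j+k}=s_{j+k}$. If the input ends before step $j+k$, this last constraint is dropped.
\end{itemize}

For the analysis, put $s_t=o_t=o_n$ for $t>n$, so that $x_t=y_t=0$ outside $[n]$. On a block, the algorithm pays no more than the following route. Stay at $s_j$ for $k-w$ steps, then serve each $s_t$ from $o_t$, and finish at $s_{j+k}$; if $w\ge1$, serve the last request from $s_{j+k}$ instead of $o_{j+k}$. By the triangle inequality this route costs at most
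\[
D\Big(y_j+y_{j+k}+\sum_{t=j+1}^{j+k}x_t\Big)+\sum_{t=j+1}^{j+k}y_t-\chi\,y_{j+k}+\sum_{u=1}^{k-w}\big(y_j+x_{j+1}+\dots+x_{j+u}\big).
\]
Given $k$, each integer $j$ defines a block with probability $1/k$. Summing over all $j$ and dividing by $k$ bounds the expected cost by $\alpha_k\sum_ty_t+\beta_kD\sum_tx_t$. By Lemma~\ref{lem:mix}, the average of this over $k$ is at most $\rho\cdot\OPT$.\qed

\section{Deterministic Page Migration}

\begin{theorem}\label{thm:det}
\leavevmode
\begin{enumerate}[(A)]
\item For every $D\ge1$ there is a finite metric space on which every deterministic algorithm with horizon $w$ has competitive ratio at least $\big(2+\sqrt3-O(D^{-1/2})\big)/(1+w/D)$.
\item If $D$ is a multiple of $200$, there is a deterministic algorithm with horizon $0$ that pays at most $3.98\cdot\OPT$ on every finite metric space. For any $D\ge200$, ratio $3.98+O(1/D)$ is achievable.
\end{enumerate}
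\end{theorem}

\subsection{The Lower Bound -- Theorem~\ref{thm:det}~(A)}

Following an algorithm with horizon $w$ at a delay of $w$ steps gives an algorithm with horizon $0$. A move of length $z$ then adds at most $wz$ to the service cost, so the total cost grows by a factor of at most $1+w/D$. We may therefore assume $w=0$.

Let $c=2+\sqrt3$, $f_i=(\sqrt3-1)^i$ and $\lambda_i=f_{i+1}/2$. Let $L\ge1$ be the least integer with $f_L\le D^{-1/2}$. Put $\eps=f_L=\Theta(D^{-1/2})$ and $n=\lceil2D/\eps^2\rceil$. We will use
\begin{equation}\label{eq:scales}
f_i+\lambda_i=c\lambda_i,\qquad 3\lambda_i\ge f_i,\qquad \sum_{i=0}^{L-1}f_i=c(1-\eps),\qquad \lambda_{L-1}=\eps/2 .
\end{equation}

\subsubsection{The metric space and the adversary}
A \emph{word} is now a sequence of between $1$ and $n$ letters. Its $j$-th letter is a triple $(b_j,i_j,e_j)$ of integers with $b_j\in\{0,1\}$, $0\le i_j<L$ and $0\le e_j<j$. The word \emph{cancels} an index $j\ge1$ if $e_t=j$ for some $t$.

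For each word $\tau$ there are two vertices, a \emph{site} $\tau$ and a \emph{hub} $h_\tau$, and we call $\tau$ their word. Any two hubs are joined by an edge of length $1$. For each index $j\le|\tau|$ that $\tau$ does not cancel, $h_\tau$ is joined to the site $\tau_{\le j}$ by an edge of length $\lambda_{i_j}$. In particular $h_\tau$ is adjacent to $\tau$, no two sites are adjacent, and all edges at a given site have the same length. Let $d$ be the shortest-path metric.

The adversary plays rounds, and we number the steps of each round from $1$. The request $s_t$ will be a word of length $t$ that extends $s_{t-1}$. Let $U_t$ be the set of vertices whose word has $s_t$ as a prefix. A round has phases $0,1,\dots$, where phase $i$ begins at step $t_i$ and $t_0=1$. At step $t$ the adversary knows $a_t$ and acts as follows.
\begin{enumerate}
\item Let $i$ be the current phase. If $t>t_i$ and $a_t\in U_{t_i}\setminus\{s_1,\dots,s_{t-1}\}$, then phase $i$ ends and $t_{i+1}=t$.
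\item If phase $L-1$ has just ended, or if $t=n+1$, the round stops without a further request. The move to $a_t$ is charged to this round, and $a_t$ is the first position of the next round.
\item Otherwise $s_t$ is obtained by appending a letter $(b,i,e)$ to $s_{t-1}$, or to the empty sequence if $t=1$. Here $i$ is the phase that is now current. If $a_t=s_j$ for some $j<t$ then $e=j$, and otherwise $e=0$. The bit $b$ is chosen so that $a_t\notin U_t$.
\end{enumerate}

\subsubsection{Proof}
\begin{lemma}\label{lem:hubs}
Each request of phase $i$ costs the algorithm at least $c\lambda_i$ to serve. If phase $i$ ends, then $d(a_{t_i},a_{t_{i+1}})\ge f_i$.
\end{lemma}

\begin{proof}
Sites in $U_t$ are adjacent only to hubs in $U_t$. By the choice of $e$, we therefore have:
\begin{itemize}
\item[$(*)$] An edge leaving $U_t$ either joins two hubs, or leads to a request $s_j\ne a_t$ with $j<t$.
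\end{itemize}
We deduce:
\begin{itemize}
\item[$(**)$] If $v\notin U_{t_i}$ and $v\notin\{s_j:j<t_i\}$, then $d(v,U_{t_i})\ge f_i$.
\end{itemize}
Indeed, consider a path from $U_{t_i}$ to $v$. If it uses an edge between hubs, its length is at least $1\ge f_i$. Otherwise it has an interior vertex $s_j$ with $j<t_i$. Then $i\ge1$, and the two edges at $s_j$ have total length at least $2\lambda_{i-1}=f_i$.

By rules 1 and 3, the vertex $a_{t_i}$ satisfies the hypothesis of $(**)$. As $a_{t_{i+1}}\in U_{t_i}$, the second claim follows.

Now let $s_t$ be a request of phase $i$. A shortest path from $s_t$ to $a_t$ starts with an edge of length $\lambda_i$ to a hub $h\in U_t\subseteq U_{t_i}$. By \eqref{eq:scales} it suffices to show that $d(h,a_t)\ge f_i$. If $a_t$ is not an earlier request of the round, then $a_t\notin U_{t_i}$, by rule 3 when $t=t_i$ and by rule 1 when $t>t_i$. So $(**)$ applies. If $a_t$ is an earlier request, then by $(*)$ a path from $h$ to $a_t$ uses an edge between hubs or passes through another earlier request $s_j$. In the first case its length is at least $1\ge f_i$. In the second it has two edges at $s_j$ and a third at $a_t$, of total length at least $3\lambda_i\ge f_i$.
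\end{proof}

Let $A$ be the algorithm's cost in a round. Let $Y$ be the sum of $\lambda_i$ over the requests of the round, where $i$ is the phase of the request. We claim that
\begin{equation}\label{eq:detalg}
A\ge c(1-\eps)(Y+D).
\end{equation}
If all $L$ phases end, Lemma~\ref{lem:hubs} and \eqref{eq:scales} give $A\ge cY+c(1-\eps)D$. Otherwise there are $n$ requests. Then $Y\ge n\eps/2\ge D/\eps$, and \eqref{eq:detalg} follows from $A\ge cY$.

Let $\tau$ be the last request of the round, and let $K$ be the number of indices it cancels. An offline schedule can serve the whole round from $h_\tau$. Moving there from the hub of the previous round costs at most $D$; we take $p_0$ to be a hub. Each cancelled request $s_j$ costs at most $1$ extra, via $h_{s_j}$. So the offline cost of the round is at most $D+Y+K$.

For each cancelled $j$, the algorithm moved onto $s_j$ during the round, since $a_j\ne s_j$. This move cost at least $D\eps/2$, and so $K\le2A/(\eps D)$. With \eqref{eq:detalg}, the offline cost of the round is at most
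\[
A\Big(\frac1{c(1-\eps)}+\frac2{\eps D}\Big)=A\Big(\frac1c+O(D^{-1/2})\Big).
\]
By \eqref{eq:detalg}, the algorithm's total cost tends to infinity with the number of rounds. This proves (A).\qed

\subsection{The Algorithm -- Theorem~\ref{thm:det}~(B)}

Let $D=200U$ for an integer $U$. The algorithm works in phases. During a phase it stays at one point $a$, and at the end it moves once. A phase has up to six consecutive \emph{blocks}, where block $b$ consists of $n_bU$ requests. Write $[v,b]$ for the average distance from a point $v$ to the requests of block $b$. We use the following weights; blank entries are zero.
\[
\begin{array}{c|rrrrrr|r}
b&1&2&3&4&5&6&\text{sum}\\\hline
n_b&58&101&100&49&104&104&516\\\hline
\kappa_{1b}&207&200&154&51&&&612\\
\kappa_{2b}&51&150&199&96&116&&612\\
\kappa_{3b}&0&100&94&72&192&154&612\\\hline
\mu_{1b}&23&201&244&144&&&612\\
\mu_{2b}&128&101&0&3&180&&412\\
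\mu_{3b}&23&1&56&0&28&104&212
\end{array}
\]
Let $J_1=\emptyset$, $J_2=\{2\}$ and $J_3=\{1,3\}$. For $i=1,2,3$, \emph{checkpoint} $i$ is the end of block $i+3$. There the algorithm can compute
\begin{align*}
G_i&=\min_{v\in X}\Big(200\,d(a,v)+\sum_b\kappa_{ib}[v,b]\Big),\\
C_i&=\sum_{b\le i+3}n_b[a,b]+G_i,\qquad\qquad
Q_i=\sum_b\mu_{ib}[a,b]+\sum_{j\in J_i}G_j .
\end{align*}
At the first checkpoint with $C_i\le Q_i$, it moves to a point $a'$ attaining $G_i$ and starts a new phase. Such a checkpoint exists. Indeed, the table gives $\sum_i\mu_{ib}=n_b\cdot|\{i:b\le i+3\}|$ for every $b$, and so $C_1+C_2+C_3=Q_1+Q_2+Q_3$.

Consider a phase that ends at checkpoint $i$, and number its steps $1,\dots,T$. Thus $o_0$ is the position of the optimum just before the phase. Let $O=\sum_{t=1}^T(y_t+Dx_t)$ be the cost of the optimum in the phase.

\begin{lemma}\label{lem:route}
$\displaystyle Q_i+\sum_b\kappa_{ib}[o_T,b]\le612\,d(a,o_0)+3.98\,O/U$.
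\end{lemma}

\begin{proof}
For $j\in J_i$, bound $G_j$ by taking $v$ to be the position of the optimum in the last step of block $j$. The left side becomes a nonnegative combination of distances between the points $a$, $o_t$ and $s_t$. Consider the formal tree that consists of the path $a,o_0,o_1,\dots,o_T$ and the edges $o_ts_t$. Bound each distance by the length of the corresponding path in this tree. We compute the resulting coefficient of each edge.

The coefficient of $d(a,o_0)$ is $\sum_b\mu_{ib}+200|J_i|=612$.

For $t$ in block $b\le i+3$, the coefficient of $y_t$ is
\[
\frac1{n_bU}\Big(\mu_{ib}+\kappa_{ib}+\sum_{j\in J_i}\kappa_{jb}\Big).
\]
Whatever $i$ is, the sum in parentheses equals $230,401,398,195,412,412$ for $b=1,\dots,6$ respectively. Each of these is at most $3.98\,n_b$.

It remains to show that the coefficient of $x_t$ is at most $3.98\,D/U=796$. Spread each weight $\kappa_{jb}$ evenly over the requests of block $b$. Let $\kappa_j^{<t}$ and $\kappa_j^{\ge t}$ be the total weight on the requests with index below $t$ and at least $t$, respectively. Define $\mu_i^{\ge t}$ in the same way. For $t$ in block $b$, the coefficient of $x_t$ is
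\[
\mu_i^{\ge t}+\kappa_i^{<t}+\sum_{j\in J_i,\ j\ge b}\big(200+\kappa_j^{<t}\big)+\sum_{j\in J_i,\ j<b}\kappa_j^{\ge t}.
\]
This is an affine function of the fraction of block $b$ that precedes $t$. Its values at fractions $0$ and $1$ are as follows.
\[
\begin{array}{c|cccccc}
&b=1&b=2&b=3&b=4&b=5&b=6\\\hline
i=1&612,\,796&796,\,795&795,\,705&705,\,612&&\\
i=2&612,\,586&586,\,785&795,\,795&795,\,792&792,\,612&\\
i=3&612,\,796&794,\,793&793,\,771&795,\,744&744,\,716&716,\,612
\end{array}
\]
No entry exceeds $796$.
\end{proof}

Let $A=U\big(\sum_{b\le i+3}n_b[a,b]+200\,d(a,a')\big)$ be the algorithm's cost in the phase. Since $\sum_b\kappa_{ib}=612$, the triangle inequality gives $612\,d(a',o_T)\le\sum_b\kappa_{ib}\big([a',b]+[o_T,b]\big)$. By the choice of $a'$, the stopping rule and Lemma~\ref{lem:route},
\[
\frac AU+612\,d(a',o_T)\ \le\ C_i+\sum_b\kappa_{ib}[o_T,b]\ \le\ 612\,d(a,o_0)+3.98\,\frac OU .
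\]
An unfinished last phase has $T\le516U=2.58D$ steps and no move. Its cost is at most
\[
T\,d(a,o_0)+\sum_{t=1}^Ty_t+T\sum_{t=1}^Tx_t\ \le\ 612U\,d(a,o_0)+3.98\,O .
\]
Summing over the phases, the distance terms telescope, and the first of them is zero. Hence the algorithm pays at most $3.98\cdot\OPT$.

For general $D\ge200$, run the algorithm for page size $D'=200\lfloor D/200\rfloor$. Passing from $D'$ to $D$ multiplies its cost by at most $D/D'=1+O(1/D)$ and does not decrease $\OPT$. This proves (B).\qed

\begin{thebibliography}{CLRW97}

\bibitem[ABF93]{ABF}
B.~Awerbuch, Y.~Bartal and A.~Fiat.
Competitive distributed file allocation.
In \emph{STOC}, 1993.

\bibitem[BBM17]{BBM}
M.~Bienkowski, J.~Byrka and M.~Mucha.
Dynamic beats fixed: On phase-based algorithms for file migration.
In \emph{ICALP}, 2017. arXiv:1609.00831.

\bibitem[BCI01]{BCI}
Y.~Bartal, M.~Charikar and P.~Indyk.
On page migration and other relaxed task systems.
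\emph{Theoretical Computer Science} 268, 2001.

\bibitem[Bie12]{B}
M.~Bienkowski.
Migrating and replicating data in networks.
\emph{Computer Science -- Research and Development} 27, 2012.

\bibitem[BS89]{BS}
D.~L. Black and D.~D. Sleator.
Competitive algorithms for replication and migration problems.
Technical Report CMU-CS-89-201, Carnegie Mellon University, 1989.

\bibitem[CGS89]{CGS}
F.~R.~K. Chung, R.~L. Graham and M.~E. Saks.
A dynamic location problem for graphs.
\emph{Combinatorica} 9, 1989.

\bibitem[CLRW97]{CLRW}
M.~Chrobak, L.~L. Larmore, N.~Reingold and J.~Westbrook.
Page migration algorithms using work functions.
\emph{Journal of Algorithms} 24, 1997.

\bibitem[IMMR20]{IMMR}
P.~Indyk, F.~Mallmann-Trenn, S.~Mitrovi\'c and R.~Rubinfeld.
Online page migration with ML advice.
arXiv:2006.05028, 2020.

\bibitem[LGW19]{LGW}
Y.~Lin, G.~Goel and A.~Wierman.
Online optimization with predictions and non-convex losses.
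arXiv:1911.03827, 2019.

\bibitem[Mat15]{M}
A.~Matsubayashi.
A $3+\Omega(1)$ lower bound for page migration.
In \emph{CANDAR}, 2015.

\bibitem[Wes94]{W}
J.~Westbrook.
Randomized algorithms for multiprocessor page migration.
\emph{SIAM Journal on Computing} 23, 1994.

\end{thebibliography}
\end{document}
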